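\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sep}{\mathfrak{s}}
\newcommand{\pd}{\partial}
\newcommand{\bs}{\boldsymbol}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\spt}{spt}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{introgeneric}{Theorem \ref{thm:generic}}
\newtheorem*{introdiscs}{Theorem \ref{thm:discs}}

\title[Generic singularities with free boundary]{A reflected separation estimate and generic singularities of mean curvature flow with free boundary}
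\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate from below the lengths of direct and reflected transverse chords along free boundary mean curvature flow in a mean convex domain of $\R^3$, allowing the flow to pass through neck singularities. We deduce that the flow of a generic embedded surface, and that of every embedded disc, is well-posed for all time and has only spheres, cylinders and their halves as singularity models.
\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow deforms a surface in the direction of steepest descent for area. An embedded surface in $\R^3$ can become singular long before it disappears, and its continuation past a singularity need not be unique. Huisken conjectured that a generic closed surface develops only spherical and cylindrical singularities. This is now a theorem, the last step being the proof of Ilmanen's multiplicity one conjecture \cite{Ilmanen} by Bamler and Kleiner \cite{BK}. The same conclusion holds for every embedded sphere, and in both cases the flow through singularities is unique.

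In the \emph{free boundary} problem, the boundary of the surface slides along a fixed barrier, which it meets at a right angle. Classical solutions were studied by Huisken \cite{Huisken89}, Stahl \cite{Stahl} and Buckland \cite{Buckland}, and weak solutions by Giga--Sato \cite{GigaSato}, Edelen \cite{Edelen} and Bao \cite{Bao}. The singularities are understood for mean convex surfaces \cite{EHIZ}, and for curves in a convex planar domain \cite{LZ} (see also \cite{BS}). For general surfaces, Bao and Haslhofer \cite{BH1,BH2} recently showed that the flow is well-posed for as long as its singularities are \emph{generic}, meaning that they are modelled, with multiplicity one, on a sphere, a cylinder, a hemisphere or one of the two half-cylinders. Ghosh \cite{Ghosh} proved uniqueness of half-cylindrical tangent flows. To our knowledge, it has remained open how often this hypothesis holds outside the mean convex class.

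We prove the free boundary version of Huisken's conjecture. The terminology is recalled in Section \ref{sec:prelim}.

\begin{introgeneric}
Let $\Omega\subset\R^3$ be a smooth, compact, mean convex domain. Let $\{K^s\}_{s\in(-1,1)}$ be regions in $\Omega$, bounded by free boundary surfaces $M^s$, such that $K^s\subset K^{s'}\setminus M^{s'}$ whenever $s<s'$. For all but countably many $s$, the flow starting from $M^s$ has the following properties for all time:
\begin{enumerate}[(a)]
\item every singularity is generic;
\item the level set flow agrees with the inner and outer flows, and so does not fatten;
\item almost every time is regular, and the first Betti number of the regular timeslices is non-increasing.
\end{enumerate}
In particular, every free boundary surface which bounds a region is a smooth limit of surfaces whose flows satisfy \textup{(a)--(c)}.
\end{introgeneric}

For discs, no perturbation is needed.

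\begin{introdiscs}
If a free boundary surface in $\Omega$ is a union of discs and spheres and bounds a region, then its flow satisfies \textup{(a)--(c)}.
\end{introdiscs}

Every free boundary surface in a convex domain bounds a region, so Theorem \ref{thm:discs} may be viewed as a two-dimensional counterpart of the theorem of Langford and Zhu \cite{LZ} on embedded arcs. It fails for annuli (see Section \ref{sec:remarks}).

Let us recall how the closed case was settled. Colding and Minicozzi \cite{CM} showed that spheres and cylinders are the only stable singularity models, and Brendle \cite{Brendle} showed that they are the only ones of genus zero. Choi--Haslhofer--Hershkovits \cite{CHH} and Hershkovits--White \cite{HW} proved that the flow through them is unique. Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCMS2} showed how to perturb away the other models of multiplicity one. Higher multiplicity was excluded by Li and Wang \cite{LiWang} under a type-I bound for the mean curvature, and by Bamler and Kleiner \cite{BK} in general. The latter proof rests on the fact that the logarithm of the distance between neighbouring sheets is a supersolution of the heat equation. Sun, Wang and Xue \cite{SWX} have since given a different proof at the first singular time. None of these results covers singularities on a curved barrier, since reflection across such a barrier does not produce a mean curvature flow.

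Our starting point is the idea of \cite{LZ}: a two-point estimate in the spirit of Huisken \cite{Huisken98} survives the presence of a barrier, provided that one passes to the formal double and counts reflected chords along with direct ones. We apply this idea to the separation between sheets. Our \emph{extended separation} is the length of the shortest chord, direct or reflected, which leaves the surface transversally. It detects both a pair of collapsing sheets and a sheet collapsing onto the barrier. We bound it from below by the maximum principle, using a comparison function built from reflected heat kernels. This function is negative near singular points and small necks, where the two-point argument would fail, and these sets are so small that it stays close to one almost everywhere else. The outcome is that tangent flows have multiplicity one at the first \emph{non-generic} time (Theorem \ref{thm:mult}), however many generic singularities came before.

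Several other ingredients are adapted from the closed case. The use of a separation function, and the principle that necks are harmless when the flow is nearly self-similar, are due to \cite{BK}, although our implementation is different. Monotonicity of the genus goes back to White \cite{White95,White26}; we need a free boundary version, which we obtain from duality on the doubled spacetime track. The passage from multiplicity one to genericity follows the density drop method of \cite{CCMS2}, with a countability argument of the kind used in \cite{FRS}.

Section \ref{sec:prelim} collects the results we quote and constructs a reflected heat kernel. Section \ref{sec:before} controls the singular set and the topology up to the first non-generic time. We define the extended separation in Section \ref{sec:separation} and estimate it in Section \ref{sec:evolution}. The main theorems are proved in Section \ref{sec:main}, and Section \ref{sec:remarks} comments on their hypotheses.

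\section{Free boundary mean curvature flow}\label{sec:prelim}

Throughout, $\Omega\subset\R^3$ is a compact domain whose smooth boundary $S$ has outward unit normal $N$ and non-negative mean curvature. Let $d$ be the distance to $S$. A point $x\in\Omega$ near $S$ has the reflection $\tilde x\doteqdot x-2d(x)Dd(x)$, which lies at distance $d(x)$ from $\Omega$. Thus
\begin{equation}\label{eq:reflection}
d(x)\le|\tilde x-y|\quad\text{and}\quad|x-y|\le3|\tilde x-y|\quad\text{for all }y\in\Omega.
\end{equation}

A \emph{free boundary surface} is a smooth, compact, embedded surface $M\subset\Omega$ which satisfies $M\cap S=\pd M$ and meets $S$ orthogonally. Its formal double is $\bs M\doteqdot(M\sqcup M)/\pd M$. Near $S$ we realise $\bs M$ as $M\cup\tilde M$. This is an embedded $C^2$ surface, since in Fermi coordinates it is the even extension of a graph with vanishing normal derivative. The differential of the reflection is within $O(d)$ of the isometry $\mathcal R\doteqdot I-2Dd\otimes Dd$, so
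\begin{equation}\label{eq:reflected curvature}
|A_{\tilde M}|\le C(1+|A|)\quad\text{and}\quad|\vec H_{\tilde M}-\mathcal R\vec H|\le C(1+d|A|).
\end{equation}
Homology is taken with $\Z_2$ coefficients. Note that $b_1(\bs M)=2b_1(M)$.

We write $Q_\varrho(x,t)\doteqdot B_\varrho(x)\times(t-\varrho^2,t+\varrho^2)$ and $Q^-_\varrho(x,t)\doteqdot B_\varrho(x)\times(t-\varrho^2,t]$. Double integrals are taken over the flow, with respect to area and time.

\subsection{Flow through singularities}

A \emph{region} is a compact set $K_0\subset\Omega$ which is the closure of its interior and whose boundary relative to $\Omega$ is a free boundary surface $M_0$. Let $K_t$ be its free boundary level set flow. The \emph{outer flow} $\M$, with timeslices $M_t$, is the relative boundary of the spacetime track of $K_t$. The \emph{inner flow} is defined in the same way from the complementary region. Level set flow preserves inclusion and disjointness \cite{GigaSato,BH2}. The set $\M$ is the support of a unit-regular, integral, free boundary Brakke flow $\mu_t$, which agrees with the classical solution while that exists \cite{Edelen,Bao}.

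A \emph{blow-up sequence} is a sequence $M^j_t=\lambda_j^{-1}(M_{t_j+\lambda_j^2t}-x_j)$ with $\lambda_j\to0$. By \cite[\S4]{Edelen}, a subsequence converges, as measures at each time, to an integral Brakke flow in $\R^3$ or a free boundary one in a half-space $\Pi$. In the second case the \emph{doubled limit}, obtained by adding the mirror image, is an integral Brakke flow in $\R^3$, and it is the limit of the doubles $\bs M^j_t$. In the first case doubling has no effect. Doubled tangent flows are self-shrinking \cite[Theorem 6.4]{Edelen}. A \emph{shrinker} is a solution of $\vec H+x^\perp/2=0$.

A point of $\M$ is \emph{regular} if, in a spacetime neighbourhood, the flow is a smooth, properly embedded free boundary flow of multiplicity one. A time is regular if all points at that time are. Unit-regularity means that a point is regular if some doubled tangent flow is a plane of multiplicity one. A singular point is \emph{generic} if each doubled tangent flow is a round sphere or cylinder of multiplicity one. The Gaussian densities of these models, $4/e$ and $\sqrt{2\pi/e}$, lie strictly between $1$ and $2$.

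The next statement combines \cite[Theorems 1.2, 1.3 and Corollary 1.5]{BH1}, where $\Omega$ is convex, with their extension to general domains in \cite{BH2}.

\begin{theorem}[Bao--Haslhofer]\label{thm:BH}
Suppose that all singular points with $t\le t_0$ are generic. Then there is $t_1>t_0$ such that the following hold for $t<t_1$. The level set flow of $M_0$ agrees with the inner and outer flows, and all singular points are generic. Each singular point $(x,t)$ has a mean convex neighbourhood: for some $\varepsilon>0$,
\[
K_{t''}\cap B_\varepsilon(x)\subset K_{t'}\setminus M_{t'}\quad\text{whenever}\quad t-\varepsilon<t'<t''<t+\varepsilon,
\]
or the same is true for the flow of the complementary region.
\end{theorem}

In a mean convex neighbourhood, every vertical line close to the singular point meets the closed set $\M$ exactly once. So $\M$ is there the graph $t=u(x)$ of a continuous function on a relatively open subset of $\Omega$.

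The \emph{first non-generic time} $T\in(0,\infty]$ is the supremum of the times before which all singular points are generic. If $T<\infty$, then Theorem \ref{thm:BH} provides a non-generic singular point at time $T$.

\subsection{A reflected heat kernel}

We need a version of Edelen's reflected kernel \cite[\S5]{Edelen} which can be used both backwards and forwards in time. Derivatives are taken in the first variable.

\begin{lemma}\label{lem:kernel}
There are $r_0>0$ and a positive function $G(x,y,\tau)$ on $\Omega\times\Omega\times(0,1]$, of class $C^2$ in $x$ and smooth in $\tau$, with the following properties.
\begin{enumerate}[(i)]
\item $\pd_\tau G-\tr_PD^2G\ge|D^\perp G|^2/G$ for every plane $P$, where $\perp$ is the projection normal to $P$.
\item $\pd_NG=0$ on $S$.
\item $G\le C\tau^{-1}e^{-|x-y|^2/C\tau}+C\tau$, and $G\ge(4\pi\tau)^{-1}e^{-|x-y|^2/4\tau}$ if $|x-y|\le r_0$.
\item Under blow-up, $G$ converges locally in $C^1$ to the Gaussian $(4\pi\tau)^{-1}e^{-|x-y|^2/4\tau}$, plus its mirror image if the limit domain is a half-space.
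\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ denote either $|x-y|$ or $|\tilde x-y|$. By \eqref{eq:reflection}, there is a constant $\beta>0$ such that $|D\varrho|\le1+\beta\varrho/4$ and $\tr_PD^2\varrho^2\ge4-\beta\varrho/4$ for small $\varrho$. If $r_0$ is small and $\varrho\le2r_0$, then the $C^2$ function $h\doteqdot\varrho^2-\beta\varrho^3$ satisfies
\[
\tr_PD^2h\ge4-11\beta\varrho\quad\text{and}\quad|Dh|^2\le4\varrho^2(1-2\beta\varrho).
\]
Setting $F\doteqdot-\log\tau-h/4\tau+8\beta\sqrt\tau$ and $\xi\doteqdot\varrho/\sqrt\tau$, we obtain
\[
\pd_\tau F-\tr_PD^2F-|DF|^2\ge\frac{\beta}{4\sqrt\tau}\left(16-11\xi+\xi^3\right)>0.
\]
This is (i) for $e^F$. Let $\chi$ be a cutoff function which equals one on $[0,r_0]$ and has support in $[0,2r_0)$. Then $\chi(\varrho)^2e^F$ satisfies (i) up to a bounded error. Define
\[
G\doteqdot\frac1{4\pi}\sum\chi(\varrho)^2e^F+C_1\tau,
\]
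where the sum is over the two choices of $\varrho$. Since $|p|^2/u$ is subadditive in $(p,u)$, (i) holds for large $C_1$. The two normal derivatives cancel on $S$, which gives (ii). Properties (iii) and (iv) follow from the formula and \eqref{eq:reflection}.
\end{proof}

For $X=(x_0,t_0)$, set $\Theta(X,\tau)\doteqdot\int G(\cdot,x_0,\tau)\,d\mu_{t_0-\tau}$. By (i) and (ii), Huisken's computation \cite{Huisken90} gives
\begin{equation}\label{eq:monotonicity}
\Theta(X,\tau_2)-\Theta(X,\tau_1)\ge\int_{t_0-\tau_2}^{t_0-\tau_1}\!\!\int\left|\vec H-D^\perp\log G\right|^2G\,d\mu_t\,dt
\end{equation}
for $0<\tau_1<\tau_2\le\min\{t_0,1\}$. The limit $\Theta(X)$ as $\tau\to0$ is the Gaussian area of any doubled tangent flow, and is at least one on $\M$. As usual, it follows that
\begin{equation}\label{eq:area}
\mu_t(B_\varrho(x))\le\Lambda\varrho^2
\end{equation}
for some $\Lambda$ and all $x,t,\varrho$. It also follows that, along a blow-up sequence, any limit of points of the doubles has density at least one in the doubled limit.

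\begin{lemma}\label{lem:regularity}
Consider a blow-up sequence with $t_j\le T$. Suppose that the doubled limit has density at most one at $Y=(y,t)$, where either $t<0$, or $t=0$ and $t_j<T$. Then, in a neighbourhood of $Y$ in $\{t\le0\}$, the rescaled flows are eventually regular with uniformly bounded curvature.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, \eqref{eq:monotonicity} bounds the quantities $\Theta(\cdot,\tau)$ by $1+\varepsilon$ near $Y$, at all small scales and for all large $j$. This excludes generic singular points, so the flows are smooth there. The curvature bound is then the local regularity theorem of White \cite{White05} and Edelen \cite[\S8]{Edelen}.
\end{proof}

In particular, convergence to a smooth limit of multiplicity one is smooth.

\subsection{Surfaces of bounded total curvature}

In the following theorem, (a) is the local Gauss--Bonnet estimate \cite[Theorem 3]{Ilmanen} and (b) follows from Simon's decomposition lemma \cite[Lemma 2.1]{Simon}. Part (c) is what is shown in the proofs of \cite[Theorems 1 and 2]{Ilmanen}, which use no other property of the timeslices. All three pass to $C^2$ surfaces by approximation.

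\begin{theorem}[Simon, Ilmanen]\label{thm:Ilmanen}
Consider $C^2$ surfaces without boundary, properly embedded in open balls of $\R^3$, whose area ratios are bounded by a fixed constant $\Lambda'$.
\begin{enumerate}[(a)]
\item If $\Sigma\subset B_{2r}$ has genus at most $g$, then $\int_{\Sigma\cap B_r}|A|^2\le2\int_\Sigma H^2+C(g,\Lambda')$.
\item If $\Sigma_j\subset B_{R_j}$, $R_j\to\infty$, and $\int_{\Sigma_j\cap B_R}|A|^2\to0$ for every $R$, then a subsequence converges as varifolds to a finite union of parallel planes with integer multiplicities.
\item If instead $\int_{\Sigma_j\cap B_R}|A|^2$ is bounded and $\int_{\Sigma_j\cap B_R}|\vec H+x^\perp/2|^2\to0$ for every $R$, then a subsequence converges as varifolds to a smooth, properly embedded shrinker with locally constant integer multiplicity.
\end{enumerate}
\end{theorem}

\section{The flow before the first non-generic time}\label{sec:before}

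\subsection{Size of the singular set}

\begin{lemma}\label{lem:singular set}
Let $T'<T$. The singular points with $t\le T'$ can be covered by finitely many cylinders $Q_{\varrho_i}$, centred on $\M$, with $\sum\varrho_i^2$ arbitrarily small. Consequently, almost every $t<T$ is regular, $\mu_t$ is the area measure of $M_t$ for every $t<T$, and
\begin{equation}\label{eq:Brakke equality}
\int f\,d\mu_{t_2}-\int f\,d\mu_{t_1}=\int_{t_1}^{t_2}\!\!\int\left(\inner{Df}{\vec H}-fH^2\right)d\mu_t\,dt
\end{equation}
for all $f\in C^1(\Omega)$ and $0<t_1<t_2<T$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:regularity}, there is $c>0$ such that $\iint_{Q^-_\varrho(X)}H^2\ge c\varrho^2$ at each of these singular points $X$, for all sufficiently small $\varrho$. They form a compact set; let $\mathcal N_\delta$ be its parabolic $\delta$-neighbourhood. Vitali's lemma provides a finite cover with $\varrho_i\le\delta$ and $\sum\varrho_i^2\le C\iint_{\mathcal N_\delta}H^2\le C\area(M_0)$. By \eqref{eq:area}, the cover has $d\mu_t\,dt$-measure at most $C\sum\varrho_i^4\le C\delta^2$. So the singular set is null, and hence $\iint_{\mathcal N_\delta}H^2\to0$ as $\delta\to0$.

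The cylinders occupy a set of times of measure at most $2\sum\varrho_i^2$, and a mass of at most $\Lambda\sum\varrho_i^2$ in each timeslice. Finally, cut $f$ off so that it vanishes on each $Q_{\varrho_i}$ and is unchanged outside $\bigcup Q_{2\varrho_i}$. The classical first variation formula then yields \eqref{eq:Brakke equality} with an error of at most $C\sum\varrho_i^2+C(\sum\varrho_i^2)^{1/2}+C\iint_{\mathcal N_{2\delta}}H^2$.
\end{proof}

\subsection{Topology}

\begin{proposition}\label{prop:topology}
If $t_1<t_2<T$ are regular times, then $b_1(M_{t_2})\le b_1(M_{t_1})$.
\end{proposition}

\begin{proof}
Glue two copies of $\M\cap\{t_1\le t\le t_2\}$ along the points which lie on $S$. Since $\M$ is a continuous graph near its singular points, the result is a compact topological three-manifold $\mathcal K$ with boundary $\bs M_{t_1}\sqcup\bs M_{t_2}$. We will show that $H^1(\mathcal K,\bs M_{t_1})=0$. This implies $b_1(\mathcal K)\le b_1(\bs M_{t_1})$. By Lefschetz duality it also implies $H_2(\mathcal K,\bs M_{t_2})=0$, so that $b_1(\bs M_{t_2})\le b_1(\mathcal K)$, and the proposition follows.

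We must show that every section over $\bs M_{t_1}$ of a double cover of $\mathcal K$ extends to $\mathcal K$. Each point with $t>t_1$ is a limit of earlier points. So an extension to $\mathcal K\cap\{t\le t_0\}$ is unique if it exists, as one sees by considering the earliest point at which two extensions differ. Moreover, a section over a compact set extends to a neighbourhood. It therefore suffices to extend a given section from $\{t<t_0\}$ to $\{t\le t_0\}$.

Trivialise the cover near a point $X$ at time $t_0$. The section becomes a locally constant $\Z_2$-valued function on the nearby points with $t<t_0$, and we need this function to be constant close to $X$.

\begin{claim}\label{claim:one piece}
If the part of $\M\cap\{t<t_0\}$ in a neighbourhood of $X$ is partitioned into finitely many relatively open pieces, then only one piece accumulates at $X$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:one piece}]
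Each piece is itself a free boundary Brakke flow in that neighbourhood. After decreasing $r_0$, it satisfies the monotonicity formula for centres near $X$, up to an error $O(\tau)$. A piece has density at least one at each of its points, and therefore also at $X$ if it accumulates there. But $\Theta(X)<2$.
\end{proof}

This suffices if $X$ is not on $S$. If it is, we partition $\M$ according to the pair of values taken by the function on the two copies. Every tangent flow at $X$ has non-empty boundary, so the piece which accumulates at $X$ contains points of $S$. The two values agree at such points, and so the function is again constant.
\end{proof}

\subsection{Curvature integrals}

Suppose that $T<\infty$ and fix $X_0=(x_0,T)\in\M$. From here until the end of \S\ref{sec:mult} we translate spacetime so that $X_0=(0,0)$, and write $T$ for the new time zero. Define
\[
\mathcal D\doteqdot\left|\vec H-D^\perp\log G(\cdot,0,-t)\right|^2\quad\text{and}\quad\mathcal W(r,R)\doteqdot B_{Rr}\times\left[-2r^2,-\tfrac{1}{100}r^2\right].
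\]

\begin{corollary}\label{cor:integrals}
For each $R$, as $r\to0$, we have $H^2\le2\mathcal D+C(R)r^{-2}$ on $\mathcal W(r,R)$, and
\[
\iint_{\mathcal W(r,R)}\mathcal D=o(r^2),\qquad\iint_{\mathcal W(r,R)}|A|^2\le C(R)r^2.
\]
\end{corollary}

\begin{proof}
The first two statements follow from Lemma \ref{lem:kernel} and \eqref{eq:monotonicity}. Together they give $\iint_{\mathcal W(r,R)}H^2\le C(R)r^2$.

At a regular time, the geodesic curvature of $\pd M_t$ is bounded by the curvature of $S$. The divergence theorem, applied to an extension of $N$, bounds the length of $\pd M_t$ by $C\int(1+|H|)$. The Gauss--Bonnet theorem and Proposition \ref{prop:topology} therefore give $\int_{M_t}|A|^2\le C+C\int_{M_t}H^2$. Hence $|A|^2$ has finite integral over the whole flow up to time $T$.

The doubles have genus at most $b_1(M_0)$. We apply Theorem \ref{thm:Ilmanen}(a) to them at regular times, use \eqref{eq:reflected curvature} with $d\le CRr$, and integrate. The result is
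\[
\iint_{\mathcal W(r,R)}|A|^2\le C\iint_{\mathcal W(r,6R)}\left(H^2+1+R^2r^2|A|^2\right)+Cr^2\le C(R)r^2.\qedhere
\]
\end{proof}

\section{Extending the separation function}\label{sec:separation}

\subsection{Direct and reflected chords}

Let $X=(x,t)$ be a regular point with $t<T$. A \emph{direct chord} from $X$ is a segment joining $x$ to another point $y\in M_t$, which may be singular. If $0<d(x)<r_0$, the \emph{reflected chord} from $X$ is the segment joining $x$ to $\tilde x$. Its length $2d(x)$ is the reflected distance from $x$ to itself, in the sense of \cite{LZ}.

A chord with unit direction $w$ is \emph{transverse} if the projection of $w$ to $T_xM_t$ has length at most $\frac12$, and \emph{strictly transverse} if the inequality is strict. The \emph{extended separation} is
\[
\sep(X)\doteqdot\inf\{\text{lengths of transverse chords from }X\}\in(0,\infty].
\]
We set $\sep=0$ at singular points.

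Near a regular point, short direct chords are almost tangential. So are short reflected chords, since they occur only near $\pd M_t$. Thus $\sep$ has a positive lower bound on every compact set of regular points, and the sets $\{\sep\le\sigma\}$ are closed for $\sigma<r_0$.

\subsection{Shortest chords}

The maximum principle can only be applied at strictly transverse chords. We next show that short minimising chords are strictly transverse, unless curvature concentrates near the base point.

\begin{lemma}\label{lem:shortest}
For every $L$ there is $\eta\in(0,1)$, depending also on the flow, with the following property. Let $X=(x,t)$ be a regular point with $t<T$, and let $\varrho_0\le1$ be such that the flow is defined at time $t-\varrho_0^2$. Suppose that
\begin{equation}\label{eq:slow}
\iint_{Q^-_\varrho(X)}H^2\le\eta\varrho^2\quad\text{for all }\varrho\le\varrho_0
\end{equation}
and
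\begin{equation}\label{eq:potential}
\int_0^{\varrho_0^2}\frac1\tau\int_{M_{t-\tau}\cap B_{\sqrt\tau}(x)}|A|^2\,d\tau\le L.
\end{equation}
If $\sep(X)\le\eta\varrho_0$, then every transverse chord from $X$ of length at most $1.1\,\sep(X)$ is strictly transverse.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $X_j=(x_j,t_j)$, with radii $\varrho_j$ and constants $\eta_j\to0$. Let $\lambda_j$ be the smaller of $\sep(X_j)$ and the least $\lambda>0$ for which $\area(\bs M_{t_j}\cap\overline B_\lambda(x_j))\ge\frac32\pi\lambda^2$. Then $0<\lambda_j\le\eta_j\varrho_j$. Blow up at $X_j$ with scale $\lambda_j$, and pass to a subsequence along which $\bs M^j_0$ converges to a measure $\bs\mu$.

By \eqref{eq:slow}, the integral of $H^2$ tends to zero on bounded subsets of $\{t\le0\}$. By \eqref{eq:Brakke equality}, all the slices $\bs M^j_t$ with $t\le0$ then converge to $\bs\mu$, uniformly on bounded time intervals. By \eqref{eq:potential}, for each $k\ge2$ and all large $j$, there is a regular time $t\in[-k^4,-k^2]$ with $\int_{M^j_t\cap B_k}|A|^2\le L/\log k$. Let $k\to\infty$ slowly with $j$. Then \eqref{eq:reflected curvature} and Theorem \ref{thm:Ilmanen}(b) show that $\bs\mu$ is a finite union of parallel planes with integer multiplicities. All limits of points of $\bs M^j_0$ lie on these planes.

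Let $P_0$ be the plane through the origin. It has multiplicity one, by the choice of $\lambda_j$. By Lemma \ref{lem:regularity}, the tangent planes at $X_j$ converge to $P_0$. Transverse chords from $X_j$ have rescaled length at least one, so no limit of their endpoints lies on $P_0$.

If $P_0$ were the only plane, the area ratio at radius $\lambda_j$ would tend to one. This would force $\lambda_j=\sep(X_j)$, and the endpoints of the shortest transverse chords would accumulate off $P_0$, which is absurd. So $\spt\bs\mu\setminus P_0$ has a point $p$ nearest to the origin. Set $h\doteqdot|p|$, and note that $p$ is normal to $P_0$.

\begin{claim}\label{claim:nearest}
$\limsup\sep(X_j)/\lambda_j\le h$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:nearest}]
If $p$ lies in the closed limit domain, then it is a limit of points of $M^j_0$, and we use direct chords. Otherwise the limit domain is a half-space $\Pi\ni0$, and the mirror image $\tilde p\in\Pi\cap\spt\bs\mu$ satisfies $|\tilde p|\le h$. If $\tilde p\notin P_0$, we may replace $p$ by $\tilde p$. If $\tilde p\in P_0$, then reflection exchanges $P_0$ with a different plane parallel to it. Both planes are then parallel to $\pd\Pi$, and $p$ is the mirror image of the origin. In this case we use the reflected chords.
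\end{proof}

The endpoints of the offending chords therefore accumulate at a point $q\in\spt\bs\mu\setminus P_0$ with $|q|\le1.1h$. The component of $q$ normal to $P_0$ has length at least $h$. So the tangential component of $q/|q|$ has length at most $(1-1.1^{-2})^{1/2}<\frac12$, a contradiction.
\end{proof}

\section{Evolution and lower bounds for the separation}\label{sec:evolution}

If $x_0\notin S$, we work in a ball disjoint from $S$. In that case $\tilde x$ should be read as $x$ in this section, and the terms involving $d$ should be omitted.

\subsection{A comparison principle}

For a function $f$ on spacetime, the heat operator of the flow is $\square f=\pd_tf-\tr_{TM_t}D^2f$. We write $\nabla$ for the tangential gradient.

\begin{proposition}\label{prop:comparison}
Fix $R$ and $L$, and let $\eta$ be given by Lemma \ref{lem:shortest}. Let $r$ be sufficiently small, $0<\varrho_0\le r$ and $0<\sigma\le\eta\varrho_0$. Let $W$ be a $C^{2,1}$ function on $(\Omega\cap\overline B_{Rr})\times[-r^2,-r^2/100]$ such that:
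\begin{enumerate}[(i)]
\item $W\le1$ everywhere, $W\le0$ where $|x|=Rr$, and $\pd_NW=0$ on $S$;
\item $\pd_tW-\tr_PD^2W\le-(Rr)^{-2}$ for every plane $P$;
\item $\M\cap\{W>0\}$ lies in a compact set of regular points, and each of its points satisfies \eqref{eq:slow} and \eqref{eq:potential};
\item $\sep>\sigma$ on $\M\cap\{W>0\}$ at time $-r^2$.
\end{enumerate}
Then $\sep\ge\frac12\sigma W^2$ on $\M\cap\{W>0\}$.
\end{proposition}

\begin{proof}
Choose $a>0$ such that $\inner{x-y}{N(x)}>-a|x-y|^2$ for all $x\in S$ and $y\in\Omega\setminus\{x\}$. We need only consider transverse chords of length at most $\sigma$ which are based in $\{W>0\}$. Give them the weighted length
\[
\ell\doteqdot\begin{cases}|x-y|\,e^{-ad(x)-ad(y)}&\text{for a direct chord,}\\ 2d(x)&\text{for a reflected chord.}\end{cases}
\]
For small $r$, the true length lies between $\ell$ and $1.1\ell$. Set $\Phi\doteqdot\log\ell-2\log W(x,t)$. It suffices to prove that $\Phi>\log(\sigma/2)$.

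By (iii), the set of chords with $\Phi\le\log(\sigma/2)$ is compact, and by (iv) it contains none at the initial time. Suppose that it is non-empty. Let $t_*$ be its earliest time, and choose a chord which minimises $\Phi$ at that time, with base point $X=(x,t_*)$. This chord minimises $\ell$ among the chords from $X$, so its length is at most $1.1\,\sep(X)$. By Lemma \ref{lem:shortest}, it is strictly transverse. All nearby chords are therefore competitors, and $\Phi$ has a local minimum there among times $t\le t_*$.

\textbf{Case (a):} the chord is reflected. Then $x\notin S$ and $\nabla\log d=2\nabla\log W$. Mean convexity gives $\Delta_{\R^3}d\le0$, and $D^2d(Dd,\cdot)=0$. If $\nu$ is a unit normal to $M_t$, it follows that
\[
\square d=-\Delta_{\R^3}d+D^2d(\nu,\nu)\ge-C|\nabla d|^2.
\]
Since $\square\log f=\square f/f+|\nabla\log f|^2$, we find for small $r$ that
\[
0\ge\square\Phi\ge\left(\tfrac12-Cd\right)|\nabla\log d|^2-2\frac{\square W}{W}>0,
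\]
a contradiction.

\textbf{Case (b):} the chord is direct, with endpoint $y$.

\begin{claim}\label{claim:interior}
Both $x$ and $y$ are regular points off $S$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:interior}]
If $x\in S$, then the outward conormal derivative of $\Phi$ in $x$ is $\inner{x-y}{N}/|x-y|^2+a>0$, which contradicts minimality.

Now let $x$ move with the flow, and regard $\Phi$ as a smooth function of $(y,t)$ in spacetime. Its spatial gradient is $V=(y-x)/|x-y|^2-aDd(y)$, which is non-zero for small $r$. By minimality, every tangent flow at $(y,t_*)$ lies in $\{\xi:\inner\xi V\ge0\}$ at negative times. If $y\notin S$, this excludes spheres and cylinders, so $y$ is regular.

If $y\in S$, then $\inner VN>0$. The doubled tangent flow is a plane orthogonal to $\pd\Pi$, a sphere or a cylinder, and so is invariant under $\xi\mapsto-\xi$. The tangent flow therefore contains a point $\xi$ interior to $\Pi$ together with the point $-\tilde\xi$. Their sum is a negative multiple of $N$, so one of them has negative inner product with $V$. This is impossible.
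\end{proof}

Set $l\doteqdot|x-y|$ and $w\doteqdot(x-y)/l$. Choose unit normals $\nu_x$ and $\nu_y$ having positive inner product with $w$. The first derivative test in $y$ gives $|w-\nu_y|\le2al$. With $v\doteqdot|\nu_x-\nu_y|$, the first derivative test in $x$ then gives
\begin{equation}\label{eq:gradient}
2|\nabla\log W|\le\frac{|w-\nu_x|}{l}+a\le\frac vl+3a.
\end{equation}

Choose orthonormal bases $e_1,e_2$ of $T_xM_{t_*}$ and $e_1',e_2'$ of $T_yM_{t_*}$ such that $e_2=e_2'$ and $e_1-e_1'=\pm vn$, where $n\doteqdot(\nu_x+\nu_y)/|\nu_x+\nu_y|$. Since $\inner w{\nu_x}\ge\sqrt3/2$ and $\nu_y$ is close to $w$, we have $\inner wn\ge0.9$. Let $\pd_i$ denote differentiation along the pair of geodesics with velocities $(e_i,e_i')$. The mean curvature terms cancel, and we obtain
\[
\Big(\pd_t-\sum_i\pd_i^2\Big)\log|x-y|=\frac{v^2}{l^2}\left(2\inner wn^2-1\right)\ge0.6\,\frac{v^2}{l^2}.
\]
By \eqref{eq:gradient}, $2|\nabla\log W|^2\le0.6\,v^2/l^2+C$. Since $\square d$ is bounded, the second derivative test yields
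\[
0\ge\Big(\pd_t-\sum_i\pd_i^2\Big)\Phi\ge0.6\,\frac{v^2}{l^2}-2|\nabla\log W|^2-2\frac{\square W}{W}-C\ge\frac2{(Rr)^2}-C,
\]
where $C$ depends only on $S$. This is false for small $r$.
\end{proof}

\subsection{Lower bounds for the separation}

\begin{theorem}\label{thm:separation}
For all $R\ge10$ and $\gamma>0$ there is $c>0$ such that, for all sufficiently small $r$,
\[
\area\left\{x\in M_{-r^2}\cap\overline B_{Rr}:\sep\le cr\right\}<\gamma r^2.
\]
\end{theorem}

\begin{proof}
We may assume that $\gamma$ is small. Let $E(r,\sigma)\doteqdot\{x\in M_{-r^2}\cap\overline B_{Rr}:\sep\le\sigma\}$.

\begin{claim}\label{claim:step}
There are $\delta,r_1>0$ such that, if $r\le r_1$, $\sigma\le\delta r$ and $\area E(r,\sigma)<\gamma r^2$, then $\area E(r/10,\sigma/10)<\gamma(r/10)^2$.
\end{claim}

The claim implies the theorem. Indeed, $\sep$ is bounded below away from the cylinders of Lemma \ref{lem:singular set}. So some $c\le\delta$ works for all $r\in[r_1/10,r_1]$, and the claim propagates the estimate to all smaller $r$.

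To prove the claim, we construct a comparison function. We will choose $L$ large, take $\eta$ from Lemma \ref{lem:shortest}, set $\varrho_0=\delta'r$ and $\delta=\eta\delta'$ with $\delta'$ small, and finally choose $r_1$ small. Write $\mathcal W\doteqdot\mathcal W(r,2R)$ and $t_2\doteqdot-r^2/100$.

Let $\psi$ be smooth and non-decreasing, with $\psi=0$ on $(-\infty,\frac12]$ and $\psi=1$ on $[1,\infty)$. Set $G_\varrho\doteqdot\psi(\tau/\varrho^2)G$, extended by zero to $\tau\le0$. By Lemma \ref{lem:kernel}, it satisfies $\pd_\tau G_\varrho\ge\tr_PD^2G_\varrho$ and the Neumann condition. To a small cylinder $Q=Q_\varrho(y,t')$ with $y\in\Omega$ we associate
\[
k_Q(x,t)\doteqdot C_2\,\varrho^2\,G_\varrho(x,y,t-t'+2\varrho^2),
\]
where the absolute constant $C_2$ is chosen so that $k_Q\ge1$ on $Q$. By \eqref{eq:area}, $\int k_Q\,d\mu_{t_2}\le C\varrho^2$.

\emph{The initial time.} Cover the compact set $E(r,\sigma)\times\{-r^2\}$ by finitely many cylinders centred on it, with $\sum\varrho_i^2\le2\gamma r^2$. Let $U_0$ be the sum of the corresponding functions $k_Q$. Since $G\le C/\tau$, we have $U_0\le C\gamma\le\frac18$ at time $t_2$.

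\emph{Singular points and points where \eqref{eq:slow} fails.} Cover the singular points in $\overline B_{Rr}\times[-r^2,t_2]$ by finitely many cylinders with $\sum\varrho_i^2\le r^3$. The remaining points of $\M$ in this set form a compact set $\mathcal G$ of regular points, near which $|A|$ is bounded. Suppose that \eqref{eq:slow} fails at $X\in\mathcal G$ for the radius $\varrho$. Then $\varrho$ has a positive lower bound independent of $X$. By Corollary \ref{cor:integrals} and \eqref{eq:area},
\[
\eta\varrho^2<2\iint_{Q^-_\varrho(X)}\mathcal D+C(R)\delta'^2\varrho^2.
\]
Choose $\delta'$ so that $C(R)\delta'^2\le\eta/2$. By Vitali's lemma, all such points $X$ are covered by finitely many cylinders with $\sum\varrho_i^2\le C\eta^{-1}\iint_{\mathcal W}\mathcal D$. Let $U_1$ be the sum of the functions $k_Q$ over both families. Corollary \ref{cor:integrals} gives $\int U_1\,d\mu_{t_2}=o(r^2)$.

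\emph{Points where \eqref{eq:potential} fails.} Choose $\varepsilon>0$ so small that the range $\tau\le\varepsilon^2$ contributes at most $L/2$ to \eqref{eq:potential} at every point of $\mathcal G$. Set
\[
U_2(x,t)\doteqdot\frac{C_3}{L}\iint_{\mathcal W}G_\varepsilon(x,y,t-t')\,|A|^2(y,t')\,d\mu_{t'}(y)\,dt'.
\]
By Lemma \ref{lem:kernel}(iii), we can choose the absolute constant $C_3$ so that \eqref{eq:potential} holds at every point of $\mathcal G$ where $U_2<1$. By Corollary \ref{cor:integrals}, $\int U_2\,d\mu_{t_2}\le C(R)r^2/L$.

Now define
\[
W\doteqdot1-\frac{|x|^2+|\tilde x|^2+12(t+r^2)}{(Rr)^2}-U_0-U_1-U_2.
\]
The function $|x|^2+|\tilde x|^2$ satisfies the Neumann condition, and for small $r$ its Hessian has trace at most $11$ over any plane. So $W$ satisfies (i) and (ii) of Proposition \ref{prop:comparison}. Where $W>0$, each $U_i$ is less than one, which gives (iii) and (iv).

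Suppose that $t=t_2$, $|x|\le Rr/10$ and $U_1+U_2\le\frac18$. Since $|\tilde x|\le3|x|$ and $R\ge10$, we have $W\ge1-0.1-0.12-0.25>\frac12$. Proposition \ref{prop:comparison} then gives $\sep\ge\sigma/8$. By Chebyshev's inequality,
\[
\area E(r/10,\sigma/10)\le8\int(U_1+U_2)\,d\mu_{t_2}\le\left(\frac{C(R)}L+o(1)\right)r^2.
\]
This is less than $\gamma r^2/100$ if we choose $L$ large and then $r_1$ small, which proves the claim.
\end{proof}

\section{Multiplicity one and generic singularities}\label{sec:main}

We will use the following facts about a smooth, properly embedded shrinker $\Sigma\subset\R^3$.
\begin{enumerate}[(S1)]
\item $\Sigma$ meets the support of every non-zero integral varifold of finite entropy which satisfies the shrinker equation. This is the Frankel property, deduced from Ilmanen's localised avoidance principle in an appendix of \cite{CCMS}. In particular, $\Sigma$ is connected.
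\item $\Sigma$ is a plane, a round sphere or a round cylinder if it has genus zero \cite{Brendle}, if its mean curvature has a sign \cite{Huisken90,CM}, if it splits off a line \cite{AL}, or if its Gaussian area is at most $\sqrt{2\pi/e}$ \cite{BW}.
\end{enumerate}

\subsection{The first non-generic time}\label{sec:mult}

\begin{theorem}\label{thm:mult}
Suppose that $T<\infty$, and let $X_0=(x_0,T)\in\M$. Every doubled tangent flow at $X_0$ is $\sqrt{-t}\,\Sigma$ with multiplicity one, where $\Sigma$ is a smooth, connected, properly embedded shrinker of genus at most $b_1(M_0)$. If $x_0\in S$, then $\Sigma$ meets $\pd\Pi$ orthogonally. The convergence is smooth on compact subsets of $\{t<0\}$.
\end{theorem}

\begin{proof}
Let $M^j_t=r_j^{-1}M_{r_j^2t}$ converge to the tangent flow. By Corollary \ref{cor:integrals}, Lemma \ref{lem:kernel}(iv) and Fatou's lemma, we can pass to a subsequence and find $t\in[-2,-1]$ with the following properties. This time is regular for every $j$, and on every ball $\int_{M^j_t}|A|^2$ is bounded and $\int_{M^j_t}|\vec H+x^\perp/2|t||^2\to0$. Since the limit is self-similar, we may adjust $r_j$ so that $t=-1$.

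By \eqref{eq:reflected curvature} and Theorem \ref{thm:Ilmanen}(c), the doubles $\bs M^j_{-1}$ converge as varifolds to a smooth, properly embedded shrinker $\Sigma$ with some multiplicity $m$. By (S1), $\Sigma$ is connected. Theorem \ref{thm:separation} says that, for each $R$,
\begin{equation}\label{eq:no collapse}
\lim_{\varepsilon\to0}\,\limsup_{j\to\infty}\,\area\left\{x\in M^j_{-1}\cap B_R:\sep\le\varepsilon\right\}=0.
\end{equation}

Suppose that $x_0\in S$ and $\Sigma=\pd\Pi$. Then $M^j_{-1}\cap B_1$ has area at least $\pi/2-o(1)$. On this set, the distance to the barrier tends to zero and the tangent planes tend to $\pd\Pi$ in measure. So the reflected chords are short and transverse outside a set of area $o(1)$, contradicting \eqref{eq:no collapse}.

Hence $\Sigma$ contains a small closed disc $D$ interior to the limit domain. Fix a small $\varepsilon>0$. Consider the points of $M^j_{-1}$ which lie on normal segments of length $2\varepsilon$ centred on $D$, and whose tangent planes are within $\varepsilon$ of the tangent plane to $D$ at the foot of the segment. Their area tends to $m\area(D)$. By the area formula, those which are alone on their segment have area at most $(1+C\varepsilon)\area(D)$. Each of the others is the base of a transverse direct chord of length at most $2\varepsilon$. So \eqref{eq:no collapse} forces $m=1$.

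Lemma \ref{lem:regularity} now gives smooth convergence, and Proposition \ref{prop:topology} gives the genus bound. If $x_0\in S$, then $\Sigma$ is symmetric across $\pd\Pi$. A symmetric embedded surface which is tangent to $\pd\Pi$ coincides with it locally, which would give $\Sigma=\pd\Pi$ by analyticity. So the contact is orthogonal.
\end{proof}

\subsection{Discs}

By Theorem \ref{thm:BH}, Lemma \ref{lem:singular set} and Proposition \ref{prop:topology}, the properties (a)--(c) of the introduction hold whenever $T=\infty$.

\begin{theorem}\label{thm:discs}
If a free boundary surface in $\Omega$ is a union of discs and spheres and bounds a region, then its flow satisfies \textup{(a)--(c)}.
\end{theorem}

\begin{proof}
Suppose that $T<\infty$. Since $b_1(M_0)=0$, Theorem \ref{thm:mult} and (S2) show that every doubled tangent flow at time $T$ is a plane, sphere or cylinder of multiplicity one. So every point at time $T$ is regular or generic, contradicting Theorem \ref{thm:BH}.
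\end{proof}

\subsection{Generic initial surfaces}

\begin{theorem}\label{thm:generic}
Let $\{K^s\}_{s\in(-1,1)}$ be regions in $\Omega$, bounded by free boundary surfaces $M^s$, such that $K^s\subset K^{s'}\setminus M^{s'}$ whenever $s<s'$. For all but countably many $s$, the flow starting from $M^s$ satisfies \textup{(a)--(c)}. In particular, every free boundary surface which bounds a region is a smooth limit of surfaces whose flows satisfy \textup{(a)--(c)}.
\end{theorem}

\begin{proof}
We mark quantities belonging to the flow of $K^s$ by a superscript. Suppose that the set $\mathcal B$ of parameters with $T^s<\infty$ is uncountable. For each $s\in\mathcal B$, choose a non-generic singular point $X^s=(x^s,T^s)$. By Theorem \ref{thm:mult} and (S2), its density exceeds $\sqrt{2\pi/e}$. So none of its doubled tangent flows is a plane, sphere or cylinder. Put $\tau^s_k\doteqdot\min\{T^s,1\}/k$, and record the data
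\[
z^s\doteqdot\Big(X^s,\ \area(M^s),\ \Theta^s(X^s),\ \big(\Theta^s(X^s,\tau^s_k)\big)_{k\ge1}\Big)\in\R^{\mathbb N}.
\]

There are $s_0\in\mathcal B$ and $s_j\in\mathcal B$, with $s_j<s_0$, such that $s_j\to s_0$ and $z^{s_j}\to z^{s_0}$. Otherwise, each $s\in\mathcal B$ would have a set $O\ni z^s$ from a countable base of $\R^{\mathbb N}$, and an integer $n$, such that $z^{s'}\notin O$ for all $s'\in\mathcal B\cap(s-1/n,s)$. Only finitely many $s$ can share a pair $(O,n)$, so $\mathcal B$ would be countable.

Write $X_j\doteqdot X^{s_j}$, $X_0\doteqdot X^{s_0}$ and $\Theta_0\doteqdot\Theta^{s_0}(X_0)$. We have $K^{s_j}_t\subset K^{s_0}_t\setminus M^{s_0}_t$ for all $t$, so the parabolic distance $r_j$ from $X_j$ to $X_0$ is positive. It tends to zero. Blow up both $\M^{s_0}$ and $\M^{s_j}$ at $X_0$ with scale $r_j$; the area ratios are uniformly bounded by \eqref{eq:monotonicity}. After passing to a subsequence:
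\begin{itemize}
\item the doubles of $\M^{s_0}$ converge to $\sqrt{-t}\,\Sigma$, as in Theorem \ref{thm:mult};
\item the doubles of $\M^{s_j}$ converge to an ancient integral Brakke flow $\bs\mu_t$;
\item the points $X_j$ converge to some $(x_\infty,t_\infty)\ne(0,0)$.
\end{itemize}

\begin{claim}\label{claim:translate}
For $t<t_\infty$, the flow $\bs\mu_t$ is $x_\infty+\sqrt{t_\infty-t}\,\Sigma$. For $t<\min\{0,t_\infty\}$, it lies in $\sqrt{-t}\,E$, where $E$ is one of the two closed regions bounded by $\Sigma$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:translate}]
The complement of the track of $\sqrt{-t}\,\Sigma$ in $\{t<0\}$ has two components. The convergence of $\M^{s_0}$ is smooth, so a compact connected subset of either component eventually lies inside or outside the rescaled double of $K^{s_0}_t$. They cannot both lie inside, because $\M^{s_0}$ is the boundary of that set. Along a subsequence, one of the components is therefore eventually outside. This gives the inclusion.

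For fixed $\tau$ and $k$, and large $j$, \eqref{eq:monotonicity} gives
\[
\Theta^{s_j}(X_j)\le\Theta^{s_j}(X_j,r_j^2\tau)\le\Theta^{s_j}(X_j,\tau^{s_j}_k).
\]
Let $j\to\infty$ and then $k\to\infty$. By the convergence of the data, both outer terms tend to $\Theta_0$. So all Gaussian integrals of $\bs\mu_t$ centred at $(x_\infty,t_\infty)$ equal $\Theta_0$. By the equality case of Huisken's formula, $\bs\mu_t=x_\infty+\sqrt{t_\infty-t}\,\mathcal V$, where $\mathcal V$ is an integral varifold of Gaussian area $\Theta_0$ satisfying the shrinker equation.

Dividing the inclusion by $\sqrt{-t}$ and letting $t\to-\infty$, we find that $\spt\mathcal V\subset E$. By (S1), $\spt\mathcal V$ touches $\Sigma$. Shrinkers are minimal for a conformal metric, so the strong maximum principle of Solomon and White \cite{SW} gives $\Sigma\subset\spt\mathcal V$. Since $\mathcal V$ is integral and has the same Gaussian area as $\Sigma$, the two coincide.
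\end{proof}

Setting $\varepsilon=(-t)^{-1/2}$, we conclude that
\[
\varepsilon x_\infty+\sqrt{1+\varepsilon^2t_\infty}\;\Sigma\subset E\quad\text{for all small }\varepsilon>0.
\]
Let $\nu$ be the unit normal to $\Sigma$ pointing into $E$. If $x_\infty=0$, then $t_\infty\ne0$ and $t_\infty\inner x\nu\ge0$, so the mean curvature of $\Sigma$ has a sign. If $x_\infty\ne0$, then $f\doteqdot\inner{x_\infty}\nu\ge0$. This function satisfies
\[
\Delta f-\tfrac12\inner x{\nabla f}=-|A|^2f\le0.
\]
Since $\Sigma$ has finite Gaussian area, a non-negative supersolution is constant. Hence either $A\equiv0$, or $f\equiv0$ and $\Sigma$ splits off a line. In every case (S2) shows that $\Sigma$ is a plane, sphere or cylinder. This contradicts the choice of $X_0$, so $\mathcal B$ is countable.

For the last statement, choose a metric on $\Omega$ which is a product near $S$ and agrees with the Euclidean metric along $S$. Since $S$ is totally geodesic for this metric, the nearby parallel surfaces of a free boundary surface $M_0$ are again free boundary surfaces. If $M_0$ bounds a region, they bound a nested family of regions, to which the first statement applies.
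\end{proof}

\section{Remarks on the hypotheses}\label{sec:remarks}

Mean convexity of $\Omega$ cannot be dropped from Theorem \ref{thm:mult}. In a spherical shell, a concentric sphere reaches the inner boundary in finite time, and the tangent flows at that time are the boundary plane.

Theorem \ref{thm:discs} does not extend to annuli. If $S$ contains a planar piece, then half of a small copy of Angenent's shrinking torus \cite{Angenent} is a free boundary annulus which contracts self-similarly to a non-generic singularity. The same example shows that the exceptional set in Theorem \ref{thm:generic} can be non-empty.

For the exceptional surfaces, our arguments describe the flow only up to and including its first non-generic time. Bamler and Kleiner \cite{BK} show that the inner and outer flows of a closed surface have multiplicity one at all later times as well. We have not proved the corresponding free boundary statement.

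\end{document}
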